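\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\g{\mathfrak g}
\def\n{\mathfrak n}
\def\Bs{{\bf B}^*}
\def\X{{\cal X}}
\def\Y{{\cal Y}}
\def\M{{\cal M}}
\def\<{\langle}
\def\>{\rangle}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\bt{\overline{\tau}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\title{\bf Products in the dual canonical basis of $U_q(\n)$\\ and the conjecture of Geiss and Schr\"oer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
In types $A$, $D$, $E$, the vectors of the dual canonical basis of $U_q(\n)$ are labelled by the irreducible components of the varieties of modules over the preprojective algebra. We prove the conjecture of Geiss and Schr\"oer: if $\Ext^1$ vanishes on a product of dense open subsets of two components, then the product of the two vectors is a basis vector, up to a power of $q$. In the other direction, we show that the expansion of the product involves a single power of $q$ if and only if $\Ext^1$ vanishes generically. Both factors may be imaginary. The proofs rest on a saturation theorem: generic vanishing of $\Ext^1$ for multiples of two components implies generic vanishing for the components themselves.
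\end{abstract}

\section{Introduction}

Let $\g$ be a simple complex Lie algebra of type $A$, $D$ or $E$, with maximal nilpotent subalgebra $\n$, and let $\Bs$ be the dual canonical basis of $U_q(\n)$. When does the product of two vectors of $\Bs$ lie in $q^\Z\Bs$? Berenstein and Zelevinsky \cite{BZ1} expected this to happen exactly when the two vectors $q$-commute. Leclerc \cite{Le} showed that it does not, by finding {\em imaginary} vectors, whose square is not in $q^\Z\Bs$. As in \cite{Le}, we write $b^{[n]}$ for the vector whose PBW parameter is $n$ times that of $b$.

A different answer was suggested by Marsh and Reineke, and made precise by Geiss and Schr\"oer \cite{GS}. Let $\Pi$ be the preprojective algebra attached to $\g$. There is a natural bijection $b\mapsto Z_b$ from $\Bs$ to the set of irreducible components of the varieties of $\Pi$-modules \cite{L2,KS}.

\begin{definition}
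Two components $Z_1,Z_2$ are {\em orthogonal} if $\Ext^1_\Pi(M,N)=0$ for a generic pair $(M,N)\in Z_1\times Z_2$. They are {\em strongly orthogonal} if there are dense open subsets $O_i\subset Z_i$ such that $\Ext^1_\Pi(M,N)=0$ for all $(M,N)\in O_1\times O_2$.
\end{definition}

Our first result is conjectured in \cite[Conjecture 5.3]{GS}.

\begin{theorem}\label{TH1}
If $Z_{b_1}$ and $Z_{b_2}$ are strongly orthogonal, then $b_1b_2\in q^\Z\Bs$.
\end{theorem}

\begin{theorem}\label{TH2}
For $b_1,b_2\in\Bs$ the following are equivalent:
\begin{itemize}
\item[\rm(i)] $Z_{b_1}$ and $Z_{b_2}$ are orthogonal;
\item[\rm(ii)] the components of $b_1^{[m]}$ and $b_2^{[n]}$ are orthogonal for some $m,n\ge1$;
\item[\rm(iii)] $b_1b_2$ is a power of $q$ times a sum of vectors of $\Bs$;
\item[\rm(iv)] $b_1^{[n]}$ $q$-commutes with $b_2$ for every $n\ge1$.
\end{itemize}
In particular, if $b_1b_2\in q^\Z\Bs$ then $Z_{b_1}$ and $Z_{b_2}$ are orthogonal.
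\end{theorem}

Leclerc's vector $b$ of type $A_5$ shows how the two statements fit together. Its component contains a dense one-parameter family of orbits, in which two general members have extensions only when they coincide \cite{GS}. So $Z_b$ is orthogonal to itself, but not strongly. Accordingly, Leclerc's formula $b^2=q^{-2}(b^{[2]}+z)$ has two terms and one power of $q$.

Earlier work mostly assumes that one of the components has an open orbit. The two notions of orthogonality then agree. In type $A$ this case was treated by Lapid and M\'{\i}nguez for large classes of multisegments \cite{LM1,LM2,LM3}, and in general by Droschl \cite{D}. Droschl also showed in type $A$ that orthogonality makes the intertwining operator invertible (see \cite[Theorem 2.2]{D}); this corresponds to (i)$\Rightarrow$(iii). Our theorems need no open orbit.

The implication (ii)$\Rightarrow$(i) is a saturation theorem. For representations of quivers it follows from the work of Schofield \cite{S}, and for quivers with potential such statements are conjectured by Fei \cite{F2}.

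Two related questions are not settled here. Lapid and M\'{\i}nguez conjecture in type $A$ that the converse of Theorem~\ref{TH1} holds \cite[Conjecture 3.4.A]{LM2}, whereas we obtain only orthogonality from $b_1b_2\in q^\Z\Bs$. Also, our saturation theorem concerns the vanishing of the generic $\Ext^1$, and not its nonzero values.

Section~\ref{SECT2} recalls how $\Pi$-modules are described by projective presentations over an auxiliary algebra. In Section~\ref{SECT3} we determine the Newton polytopes of the vectors of $\Bs$. Section~\ref{SECT4} proves the saturation theorem, and studies the one-parameter families which prevent orthogonal components from being strongly orthogonal. Theorems~\ref{TH1} and~\ref{TH2} are proved in Section~\ref{SECT5} with the help of quiver Hecke algebras. Section~\ref{SECT6} gives the consequences for affine Hecke algebras and quantum affine algebras.

\section{Preprojective algebras and presentations}\label{SECT2}

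\subsection{}
Fix a reduced word $(i_1,\ldots,i_r)$ for the longest element of the Weyl group. We identify an element $f$ of the graded dual of $U(\n)$ with the polynomial
\[
\sum_{a\in\N^r}f\bigl(e_{i_r}^{(a_r)}\cdots e_{i_1}^{(a_1)}\bigr)\,t^a ,
\]
and we order the exponents lexicographically. The string parameters form a submonoid of $\N^r$, whose elements we call {\em labels}. The vector $b(x)\in\Bs$ with label $x$ gives at $q=1$ a polynomial with nonnegative coefficients and leading term $t^x$. One has $b(nx)=b(x)^{[n]}$ \cite{BZ1,BZ2}. Put $Z(x)=Z_{b(x)}$.

For a $\Pi$-module $M$, let ${\cal F}_{a,M}$ be the variety of flags of submodules $M=M_0\supset\cdots\supset M_r=0$ in which $M_{k-1}/M_k$ has dimension vector $a_k\alpha_{i_k}$. Let $x(M)$ be the largest $a$ with ${\cal F}_{a,M}\ne\emptyset$, and put $\varphi_M=\sum_a\chi({\cal F}_{a,M})t^a$. Then $x(M)$ is a label, and the modules with $x(M)=x$ form a dense open subset of $Z(x)$. The generic values $\varphi(x)$ of $\varphi_M$ on the components $Z(x)$ form the dual semicanonical basis \cite{L3}. It is a $\Z$-basis of the graded dual of $U_\Z(\n)$.

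\subsection{}
Let $T=\bigoplus T_k$ be the cluster-tilting module denoted by $W_{\bf i}$ in \cite{GLS}, and let $A$ be the opposite of its stable endomorphism algebra. The simple $A$-modules are indexed by those $k$ for which there is a next index $k^+>k$ with $i_{k^+}=i_k$. For an $A$-module $U$, and for $a,b\in\R^r$, put
\[
[U]=\sum_k(\dim U_k)(\varepsilon_{k^+}-\varepsilon_k),\qquad
\<a,b\>=\frac12\sum_{j<l}(\alpha_{i_j},\alpha_{i_l})(a_jb_l-a_lb_j),
\]
where $(\varepsilon_k)$ is the standard basis of $\Z^r$. The vector $[U]$ determines the dimension vector of $U$. We write $\<U,b\>$ for $\<[U],b\>$, and $D$ for the monoid of all the $[U]$.

A {\em presentation} is a map $f:P_1\to P_0$ between projective $A$-modules. Its {\em weight} is the linear form $U\mapsto\hom(P_0,U)-\hom(P_1,U)$, where $\hom=\dim\Hom$. A generic presentation of given weight does not depend on the choice of $P_0,P_1$, up to homotopy.

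To a $\Pi$-module $M$ we attach the $A$-modules $M^+=\Ext^1_\Pi(T,M)$ and $M^-=\underline{\Hom}_\Pi(T,M)$. We use the following known facts. They combine \cite[Theorems 1--5]{GLS} with the properties of the index in \cite{Pa,Pl}; the Chamber Ansatz expresses the index of $M$ through $x(M)$.

\begin{itemize}
\item[(P1)] ${\cal F}_{a,M}$ is isomorphic to the variety of submodules $U\subset M^+$ with $x(M)+[U]=a$. The label $x(M)$ and the numbers $\hom(T_k,M)$ determine each other linearly. The vector $x(M)+[M^+]$ is a linear function of the numbers $\hom(M,T_k)$.

\item[(P2)] A resolution $0\to T''\to T'\to M\to0$ by modules of ${\rm add}\,T$ induces a presentation $f$ with $\coker f=M^-$ and $\ker\nu f=M^+$, where $\nu$ is the Nakayama functor. The map $\Hom(f,U)$ has kernel $\Hom(M^-,U)$ and cokernel $\Hom(U,M^+)^*$, and
\begin{equation}\label{eqw}
\hom(M^-,U)-\hom(U,M^+)=\<U,x(M)\>.
\end{equation}
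A generic map $T''\to T'$ gives a generic presentation, and a generic point of $Z(x(M))$.

\item[(P3)] We have $\dim\Ext^1_\Pi(M,N)=\hom(N^-,M^+)+\hom(M^-,N^+)$. Every map $N^-\to M^+$ is the connecting map of an extension $0\to M\to E\to N\to0$. If $U$ is its image, then $x(E)=x(M)+x(N)+[U]$ and $M^+/U\subset E^+$.

\item[(P4)] For $A$-modules $U,U'$, the antisymmetrization of $\hom(U,U')-\dim\Ext^1_A(U,U')$ is $\pm\<U,U'\>$.
\end{itemize}
If $Z(x)$ and $Z(y)$ are orthogonal, the direct sums of their points are dense in a component \cite{CBS}, which must be $Z(x+y)$.

\subsection{}
Let $\eta$ be a linear form on dimension vectors. Among the submodules of an $A$-module $X$ on which $\eta$ is maximal, there is a smallest one $\tau_\eta X$ and a largest one $\bt_\eta X$. The form $\eta$ is positive on the nonzero quotients of $\tau_\eta X$, and negative on the nonzero submodules of $X/\bt_\eta X$. The module $\bt_\eta X/\tau_\eta X$ is {\em $\eta$-semistable}: $\eta$ vanishes on it and is $\le0$ on its submodules. The semistable modules form an abelian category, whose simple objects are the {\em stable} modules \cite{Ki}. We regard a label $y$ as the linear form $\<-,y\>$.

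Let $\eta$ be integral, $n$ sufficiently divisible, and $f$ generic of weight $n\eta$. By a theorem of Fei \cite{F1},
\begin{equation}\label{eqF}
\dim\ker\Hom(f,X)=n\max_{U\subset X}\eta(U),\qquad
\dim\coker\Hom(f,X)=n\max_{U\subset X}\bigl(-\eta(X/U)\bigr).
\end{equation}

\begin{lemma}\label{LEMtrace}
For $n$ sufficiently divisible and $f$ generic of weight $n\eta$, a generic map $\coker f\to X$ has image $\tau=\tau_\eta X$.
\end{lemma}

\begin{proof}
For $m$ large, the form $m\eta-\dim$ is $\ge0$ on the quotients of $\tau$. For $k\ge\dim\tau$ sufficiently divisible, (\ref{eqF}) gives $g$ of weight $k(m\eta-\dim)$ with $\Hom(g,\tau)$ onto. For $f=g\oplus(0\to A^k)$, the map $\Hom(f,\tau)$ is onto and $\tau$ is a quotient of $\coker f$. The conjunction of these two properties is open. By (\ref{eqF}), for generic $f$ we also have $\hom(\coker f,X)=\hom(\coker f,\tau)$.
\end{proof}

We shall also need a dimension count. Let $f:P_1\to P_0$ have weight $\eta$, and let $I\ne0$ be a module. For a surjection $p:P_0\to I$, the equation $pf=0$ imposes $\hom(P_1,I)$ independent linear conditions on $f$. So the pairs $(f,p)$ with $pf=0$ form a variety of dimension at most $\hom(P_1,P_0)+\eta(I)$. There is a dual count for injections $I\to\nu P_1$. Since $p$ can be rescaled, we get
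\begin{equation}\label{eqc}
{\rm codim}\{f\mid \coker f\twoheadrightarrow I\}\ge1-\eta(I),\qquad
{\rm codim}\{f\mid I\hookrightarrow\ker\nu f\}\ge1+\eta(I).
\end{equation}

\subsection{}
Let $U\subset M^+$. By (P3) there is an extension $0\to M\to E\to T'\to0$, with $T'\in{\rm add}\,T$, whose connecting map has image $U$. Then $E^+=M^+/U$, and $E^-\to(T')^-\to U\to0$ is exact. Splicing with the presentation of $E^-$, we obtain a complex $C_U=(P^{-2}\to P^{-1}\to P^0)$ of projective $A$-modules, with $P^0=(T')^-$. By (P2) and (P3), the complex $\Hom(C_U,X)$ has
\begin{equation}\label{eqC}
H^0=\Hom(U,X),\qquad H^2=\Hom(X,M^+/U)^*,\qquad \chi=\<x(M)+[U],X\>.
\end{equation}
In particular, the class of $C_U$ in the Grothendieck group of projective modules is a linear function of $x(M)+[U]$.

\section{Newton polytopes}\label{SECT3}

\subsection{}
Let $\Delta(M)$ be the convex hull of the points $x(M)+[U]$ with $U\subset M^+$. Each vertex comes from a unique submodule. Hence $\Delta(M)$ is the Newton polytope of $\varphi_M$, and the vertices have coefficient $1$. We have $\Delta(M\oplus N)=\Delta(M)+\Delta(N)$.

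Choose a dense open subset $Z(x)^\circ\subset Z(x)$ on which $x(M)=x$, and on which the sets of dimension vectors of submodules of $M^+$ and of $M^-$ are constant. Put $\Delta(x)=\Delta(M)$ for $M\in Z(x)^\circ$.

Let $\theta$ be a linear form on $\R^r$ which is injective on $\Z^r$, and let $x_\theta$ be the vertex of $\Delta(x)$ at which $\theta$ is maximal. The modules with $\tau_\theta X=X$ and those with $\tau_\theta X=0$ form a torsion pair $({\cal T},{\cal T}')$. Both conditions are open in the module varieties.

\begin{lemma}\label{LEMunif}
For every $d$ there is a presentation $g$ such that, for all modules $X$ of dimension $\le d$, the map $\Hom(g,X)$ is surjective if $X\in{\cal T}$ and injective if $X\in{\cal T}'$. Moreover, such an $X$ lies in ${\cal T}$ if and only if it is a quotient of a power of $\coker g$.
\end{lemma}

\begin{proof}
Choose integral forms $\eta,\eta'$ which have the same sign as $\theta$ in dimension $\le d$, with $\eta<\eta'$ on the simple modules. By (\ref{eqF}) and noetherianity, after scaling both forms, every $X\in{\cal T}$ of dimension $\le d$ admits $g_X:Q_1\to Q_0$ of weight $\eta$ with $\Hom(g_X,X)$ onto.

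Let $c$ exceed the dimensions of the module varieties concerned. Multiplication by a nonzero polynomial $p$ of degree $<c$ is an injection $\mu_p:\C^m\to\C^{m+c-1}$, so $\Hom(g_X\otimes\mu_p,X)$ is onto. Consider the closed cone of maps $Q_1^m\to Q_0^{m+c-1}$ for which surjectivity fails at $X$. It is empty or meets a $c$-dimensional subspace only in $0$, so it has codimension $\ge c$. Hence a generic presentation of weight $m\eta+(c-1)\hom(Q_0,-)$ works for all $X$ at once. So does one of any larger weight.

Dually, injectivity on ${\cal T}'$ holds generically for all weights $\le m\eta'-\kappa$, with $\kappa\ge0$ independent of $m$. For $m$ large some weight satisfies both bounds. Let $g$ be generic of this weight, and put $L=\coker g$.

A quotient of $L^k$ of dimension $\le d$ has no nonzero quotient in ${\cal T}'$, so it lies in ${\cal T}$. Conversely, let $X\in{\cal T}$ and let $X_0\in{\cal T}$ be the sum of the images of the maps $L\to X$. Since $\Hom(g,X_0)$ is onto, every map $L\to X/X_0$ lifts to $X$, and so is zero. The weight of $g$ is positive on the nonzero quotients of $X$. Therefore $X_0=X$.
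\end{proof}

The next proof adapts Mukai's Chern class argument for the connectedness of moduli spaces \cite{Mu}.

\begin{proposition}\label{PROinj}
The map $x\mapsto x_\theta$ is injective.
\end{proposition}

\begin{proof}
Suppose that $x_\theta=x'_\theta$. Take $M\in Z(x)$ and $M'\in Z(x')$ generic, and put $U=\tau_\theta M^+$, $U'=\tau_\theta (M')^+$. We show that $U'$ has a quotient with the dimension vector of $U$. By symmetry this gives $[U]=[U']$, hence $x=x'$.

Take $g$ as in Lemma~\ref{LEMunif} with $d$ large. Replacing $g$ by a power, we may assume that $L=\coker g$ maps onto $U$ and onto $U'$. Let $\eta$ be the weight of $g$. Let ${\cal G}$ be the projective variety of quotients $X$ of $L$ with $[X]=[U]$. All these quotients lie in ${\cal T}$.

Lift $L\to U$ to a map of complexes $g\to C_U$. By (\ref{eqC}), for $X\in{\cal G}$ the cone of $\Hom(C_U,X)\to\Hom(g,X)$ has cohomology only in degree $0$. This cohomology is a vector bundle ${\cal E}$ on ${\cal G}$, of rank
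\[
\eta(U)-\<x_\theta,U\>=\eta(U)+\<U,x\>,
\]
and the sequences $0\to\Hom(U,X)\to\Hom(L,X)\to{\cal E}_X$ are exact. So the quotient map $L\to X$ defines a section of ${\cal E}$ whose only zero is the point $U$.

Let $\rho$ be the local dimension of the module variety at $U$, minus the dimension of the group acting on it. Since $\Hom(L,-)$ is a vector bundle over ${\cal T}$, the variety ${\cal G}$ has dimension $\eta(U)+\rho$ at $U$. Now consider the pairs formed by a presentation $f$ of weight $\<-,x\>$ and a submodule of $\ker\nu f$ of class $[U]$. By the count preceding (\ref{eqc}), near $(M,U)$ they form a variety whose dimension exceeds that of the space of presentations by $\rho-\<U,x\>$. As $M$ is generic, this number is $\ge0$.

Thus some component ${\cal G}_0$ through $U$ has dimension at least the rank of ${\cal E}$. Our section has exactly one zero on ${\cal G}_0$. So the dimension equals the rank, and the top Chern number of ${\cal E}$ on ${\cal G}_0$ is positive.

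The same construction with $C_{U'}$ gives a bundle ${\cal E}'$ on ${\cal G}$, with a section that vanishes exactly at the quotients of $U'$. The complexes $C_U$ and $C_{U'}$ have the same class, so ${\cal E}$ and ${\cal E}'$ have the same rank and Chern classes. Hence the section of ${\cal E}'$ has a zero.
\end{proof}

\subsection{}
Part (a) below is the analogue of the valuative independence of theta functions \cite{CMMM}. Part (b) is an instance of a conjecture in \cite{F1}.

\begin{proposition}\label{PRONewt}
{\rm(a)} Over any field, the Newton polytope of $\sum c_x\varphi(x)$ is the convex hull of the $\Delta(x)$ with $c_x\ne0$.

{\rm(b)} The Newton polytope of $b(x)$ is $\Delta(x)$. Every exponent of $b(x)$ has the form $x+[U]$ with $U\subset M^+$, for any $M\in Z(x)^\circ$.

{\rm(c)} If $b(s)$ occurs in $b(x)b(y)$, then $s\in x+y+D$ and $\Delta(s)\subset\Delta(x)+\Delta(y)$.

{\rm(d)} $\Delta(nx)=n\Delta(x)$ for all $n\ge1$.
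\end{proposition}

\begin{proof}
(a) By Proposition~\ref{PROinj}, the $\theta$-leading terms cannot cancel.

(b) The vector $\varphi(x)$ occurs in $b(x)$, so one inclusion follows from (a). Suppose that $t^a$ occurs in $b(x)$. Then the simple perverse sheaf dual to $b(x)$ is a summand, up to shift, of Lusztig's complex for flags of type $a$. The singular support of this sheaf contains $Z(x)$ \cite{KS}. That of the complex consists of modules with ${\cal F}_{a,M}\ne\emptyset$ \cite[\S13]{L2}. We conclude by (P1).

(c) This follows from (b) and the positivity of the structure constants.

(d) By (c), $\Delta(x+y)\subset\Delta(x)+\Delta(y)$. Let $p$ be a large prime. The Frobenius splitting $e_i^{(a)}\mapsto e_i^{(pa)}$ is an algebra endomorphism of $U_\Z(\n)\otimes{\mathbb F}_p$ \cite[35.1]{L1}, \cite{KuL}. Compose $\varphi(px)$ with it. In the resulting linear form, the coefficient of $t^a$ is that of $t^{pa}$ in $\varphi(px)$. Its leading term is $t^x$, so it involves $\varphi(x)$, and (a) gives $p\Delta(x)\subset\Delta(px)$. Hence (d) holds for the powers of $p$. For $p^k>n$ we have $p^k\Delta(x)\subset\Delta(nx)+(p^k-n)\Delta(x)$, and we cancel.
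\end{proof}

\begin{corollary}\label{CORrec}
Let $M\in Z(x)^\circ$ and $N\in Z(y)^\circ$. If $\<U,y\>\le0$ for all submodules $U$ of $M^+$, then $\<Q,x\>\ge0$ for all quotients $Q$ of $N^-$.
\end{corollary}

\begin{proof}
We may take $N$ generic. By (\ref{eqF}), $\Hom(N_m^-,M^+)=0$ for some $m$ and generic $N_m\in Z(my)$. By (\ref{eqw}), the quotients of $N_m^-$ satisfy the inequality. So it suffices to show that the polytope of submodules of $N_m^-$ is $m$ times that of $N^-$.

Choose surjections $P\to N$ and $P^m\to N_m$, with $P$ a projective $\Pi$-module. Their kernels $K,K_m$ satisfy $K^+=N^-$ and $K_m^+=N_m^-$. Since $P$ is both projective and injective, the variety of short exact sequences with middle term $P$ is smooth, with irreducible fibres, over open subsets of the module varieties of both end terms. Hence $K$ and $K_m$ are generic in components $Z(y')$ and $Z(y'')$. The formula of \cite[Lemma 1]{CB} for $\dim\Ext^1_\Pi$ gives
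\[
\hom(K,T_k)=\hom(P,T_k)+\hom(T_k,N)-(\underline{\dim}\,N,\underline{\dim}\,T_k).
\]
So $\hom(K_m,T_k)=m\hom(K,T_k)$, and $y''+[K_m^+]=m(y'+[K^+])$ by (P1). For $\theta$ positive on $D\setminus\{0\}$, this says $y''_\theta=my'_\theta=(my')_\theta$. Hence $y''=my'$, and Proposition~\ref{PRONewt}(d) finishes the proof.
\end{proof}

\section{Orthogonal components}\label{SECT4}

\subsection{}\label{SS4.1}
For two labels $x,y$ put
\[
\sigma(x,y)=\max_{a\in\Delta(x)}\<a,y\>\ \ge\ \<x,y\>.
\]
We write $x\perp y$ if $\sigma(x,y)+\sigma(y,x)=0$, that is, if $\sigma(x,y)=\<x,y\>$ and $\sigma(y,x)=\<y,x\>$. The sum is a form of Cao's $F$-invariant \cite{Ca}. By (P3) and (\ref{eqw}), orthogonality of $Z(x)$ and $Z(y)$ implies $x\perp y$. By Proposition~\ref{PRONewt}(d), $x\perp y$ is equivalent to $mx\perp ny$ for $m,n\ge1$.

For the rest of this section we fix $x\perp y$. Let $\Y=x^\perp$ and $\X=\Y^\perp$. Then $\Y=\X^\perp$, $x\in\X$ and $y\in\Y$. All the statements below remain true with $\X$ and $\Y$ exchanged.

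Let $\M$ be the class of $\Pi$-modules $M$ such that $\<U,v\>\le0\le\<Q,v\>$ for all $v\in\Y$, all submodules $U$ of $M^+$ and all quotients $Q$ of $M^-$. By (\ref{eqw}), (\ref{eqF}) and (P3), an equivalent condition is
\begin{equation}\label{eqM}
\Ext^1_\Pi(M,G)=0\quad\mbox{for $v\in\Y$, $n$ sufficiently divisible and $G\in Z(nv)$ generic.}
\end{equation}
So $\M$ is closed under extensions, and $x(M)\in\X$ for $M\in\M$. In a given dimension only finitely many $v$ need to be tested, so membership in $\M$ is an open condition. By Corollary~\ref{CORrec}, $\M$ contains $Z(u)^\circ$ for every $u\in\X$. In particular $\X$ is a monoid.

Fix an integer $d$. We call a label $u$ {\em small} if $\dim M^+\le d$ on $Z(u)^\circ$, and we take $d$ so large that $x$ and $y$ are small. A monoid is Zariski dense in its span. We can therefore choose $z\in\X$ and $w\in\Y$ such that, for all modules $S$ of dimension $\le d$,
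\[
\<S,z\>=0\Rightarrow\<S,\X\>=0,\quad
\<S,w\>=0\Rightarrow\<S,\Y\>=0,\quad
\<S,z+w\>=0\Rightarrow\<S,\X+\Y\>=0.
\]
From now on $\theta=z+w$.

\subsection{}
Let $u\in\X$ be small and $M\in Z(u)^\circ$. Write $\tau=\tau_zM^+$ and $\bt=\bt_zM^+$. Let $\Sigma(M)$ be the set of isomorphism classes of the $z$-stable composition factors of $\bt/\tau$. For a small label in $\Y$ we use $w$ in place of $z$.

By Lemma~\ref{LEMtrace}, for $n$ sufficiently divisible and $G\in Z(nz)$ generic, a generic extension
\begin{equation}\label{eqE}
0\to M\to E\to G\to0
\end{equation}
has connecting map with image $\tau$. Then $E\in\M$ and $M^+/\tau\subset E^+$.

\begin{proposition}\label{PROface}
Let $S$ be $\tau$ or an element of $\Sigma(M)$. Then $[S]$ lies in the span of $\X$, and $S$ is $v$-semistable for every $v\in\Y$.
\end{proposition}

\begin{proof}
Both assertions hold for the image of any map $(E')^-\to E^+$ with $E,E'\in\M$, by (P3) and the definition of $\M$. This settles the case of $\tau$.

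Choose a chain $\tau=U_0\subset U_1\subset\cdots\subset\bt$ with $z$-stable factors. We construct by induction modules $E_j\in\M$ with $M^+/U_j\subset E_j^+$, starting from (\ref{eqE}). Let $S=U_{j+1}/U_j\subset E_j^+$. It is enough to find $E'\in\M$ and a surjection $(E')^-\to S$. Indeed $S$ is then an image as above, and the corresponding extension serves as $E_{j+1}$.

Take $n$ large and $G\in Z(nz)^\circ$. Put $u'=x(E_j\oplus G)\in\X$, and consider the space of maps $T''\to T'$ given by a resolution of $E_j\oplus G$. Since $\<S,u'\>=0$, the matrix $\Hom(f,S)$ is square. Its determinant vanishes at $E_j\oplus G$, because $S\subset E_j^+$. Let $E'$ be generic in a component of the zero locus through this point. This component has codimension $\le1$. We have $\Hom((E')^-,S)\ne0$, and $E'\in\M$ by openness.

The proper nonzero submodules $I$ of $S$ satisfy $\<I,u'\>\le-n+{\rm const}$, and they form a family whose dimension does not depend on $n$. By (\ref{eqc}), for $n$ large they occur as quotients of $\coker f$ only in codimension $\ge2$. So $(E')^-$ maps onto $S$.
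\end{proof}

Since $\<-,w\>\le0$ on the submodules of $M^+$, the proposition shows that $z$ and $\theta$ attain their maxima on the same submodules. Thus
\begin{equation}\label{eqth}
\tau=\tau_\theta M^+,\qquad \bt=\bt_\theta M^+,\qquad \sigma(u,\theta)=\sigma(u,z)+\<u,w\>.
\end{equation}
Moreover $\Sigma(M)$ is contained in the set ${\cal S}$ of classes of $\theta$-stable modules of dimension $\le d$.

\subsection{}
We can now prove the saturation theorem.

\begin{theorem}\label{THsat}
If $x\perp y$, then $Z(x)$ and $Z(y)$ are orthogonal.
\end{theorem}

\begin{proof}
Fix $M\in Z(x)^\circ$ and let $N\in Z(y)^\circ$ be generic. By symmetry and (P3), it suffices to show that $\Hom(N^-,M^+)=0$. We treat $M^+/\bt$, $\tau$ and the elements of $\Sigma(M)$ in turn.

The form $\<-,z\>$ is $\ge0$ on the quotients of $N^-$, and negative on the nonzero submodules of $M^+/\bt$. So $\Hom(N^-,M^+/\bt)=0$.

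In (\ref{eqE}) we may take $G$ with $\Ext^1_\Pi(N,G)=0$, by (\ref{eqM}) for $N$. Since $\tau$ is a quotient of $G^-$, we get $\Hom(\tau,N^+)=0$. As $\<\tau,y\>=0$, formula (\ref{eqw}) gives $\Hom(N^-,\tau)=0$.

Finally let $S\in\Sigma(M)$. A nonzero map $N^-\to S$ is onto, because $S$ is $z$-stable and $\<-,z\>\ge0$ on the image. But $\<S,y\>=0$. By (\ref{eqc}), there is no such surjection for generic $N$.
\end{proof}

In particular $\Delta(u+v)=\Delta(u)+\Delta(v)$ for $u\in\X$ and $v\in\Y$.

\subsection{}
We make ${\cal S}$ into a graph by joining $S$ and $S'$ when $\Ext^1_A(S,S')\ne0$ or $\Ext^1_A(S',S)\ne0$.

\begin{lemma}\label{LEMblock}
Let $u\in\X$ be small and $M\in Z(u)^\circ$. Then $\Sigma(M)$ is a union of connected components of ${\cal S}$, and each of them contains a submodule of $M^+/\tau$.
\end{lemma}

\begin{proof}
Put $H=\bt/\tau$. Any map from a $\theta$-semistable module to $M^+/\tau$ has its image in $H$. Let $S\in{\cal S}\setminus\Sigma(M)$. By (\ref{eqC}) and Proposition~\ref{PROface}, the complex $\Hom(C_\tau,S)$ has $H^0=H^2=0$ and $\chi=0$, so it is exact. For an extension $0\to H\to H'\to S\to0$, comparison of the groups $H^2$ shows that the inclusion $H\to M^+/\tau$ extends to $H'$. Hence $\Ext^1_A(S,H)=0$.

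For every semistable submodule $H_1\subset H$ we have $\Hom(S,H/H_1)=0$, so $\Ext^1_A(S,H_1)=0$. Since $\<S,H_1\>=0$, (P4) gives $\Ext^1_A(H_1,S)=0$. Write $S'\in\Sigma(M)$ as a quotient $H_2/H_1$ of two such submodules. As $\Hom(H_1,S)=0$, we obtain $\Ext^1_A(S',S)=0$, and then $\Ext^1_A(S,S')=0$ by (P4). This proves the first assertion. The second holds because $H$ splits according to the connected components.
\end{proof}

\begin{lemma}\label{LEMjump}
Let $M\in Z(x)^\circ$ and $N\in Z(y)^\circ$. If $\Sigma(M)$ meets $\Sigma(N)$, then $\Ext^1_\Pi(M,N)\ne0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{LEMblock}, some $S\in\Sigma(M)$ embeds in $N^+/\tau_wN^+$. Form the extension $0\to N\to E\to G\to0$ as in (\ref{eqE}), with $G\in Z(nw)$ and $\Ext^1_\Pi(M,G)=0$. Then $S\subset E^+$ and $x(E)\in\Y$. Suppose that $\Ext^1_\Pi(M,N)=0$. Then $\Ext^1_\Pi(M,E)=0$, so $\Hom(E^-,M^+)=0$. By Proposition~\ref{PROface}, $S$ is a quotient of a submodule $U\subset M^+$ with $\<U,x(E)\>=0$. Formula (\ref{eqw}) now gives $\Hom(U,E^+)=0$, a contradiction.
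\end{proof}

\begin{lemma}\label{LEMmove}
Let $u\in\X$ be small and $S\in{\cal S}$. Then $S\notin\Sigma(M)$ for generic $M\in Z(u)$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{LEMblock} the connected component of $S$ is finite, and one of its elements $S'$ embeds in $M^+/\tau$ for generic $M$. By \cite[Theorem 3.1]{AL}, the generic extensions of generic points of two components are dense in a component. Apply this to (\ref{eqE}). We find $u'\in\X$ such that $S'\subset E^+$ for generic $E\in Z(u')$. Since $\<S',u'\>=0$, this contradicts (\ref{eqc}).
\end{proof}

\subsection{}
The moduli spaces of $\theta$-semistable $A$-modules are projective \cite{Ki}. Suppose that $S\in{\cal S}$ is not an isolated point of its moduli space. By semistable reduction, there is a family $S(c)$ of semistable modules over a smooth connected projective curve, which contains $S$ and is not constant in the moduli space. Almost all its members are stable, and each stable module occurs finitely often.

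\begin{proposition}\label{PROcurve}
Let $u\in\X$ be small, with $\Delta(u)\subset m\Delta(x)$ and $\sigma(u,\theta)=m\,\sigma(x,\theta)$ for some $m\ge1$. Suppose that $S$ embeds in $(M')^+/\tau'$, where $M'\in Z(u)^\circ$ and $\tau'=\tau_\theta(M')^+$. Let $O\subset Z(x)^\circ$ be dense and open. Then for all but finitely many $c$ there is $M\in O$ with $S(c)\in\Sigma(M)$.
\end{proposition}

\begin{proof}
For any $M$ and $U\subset M^+$, the $\Hom(C_U,S(c))$ form a complex of vector bundles on the curve. The degree of its determinant is $\phi(x(M)+[U])$, for a linear form $\phi$ which depends only on the family.

For $M'$ and $\tau'$, this complex has $H^0=0$ and $\chi=0$ at every point. So it reduces to a map between two bundles of the same rank. By (\ref{eqC}), this map fails to be invertible at $S$, and it is invertible at almost every point. Hence $\phi(u+[\tau'])\ne0$.

By hypothesis, $u+[\tau']$ lies in $m$ times the face of $\Delta(x)$ on which $\<-,\theta\>$ is maximal. So $\phi$ is nonzero at a vertex of this face. For any $M\in O$, this vertex is $x+[U]$ with $\tau\subset U\subset\bt$, and $\Hom(C_U,S(c))$ is not exact for some $c$. Its Euler characteristic is zero by Proposition~\ref{PROface}. Thus $\Hom(U,S(c))\ne0$ or $\Hom(S(c),M^+/U)\ne0$. In both cases $S(c)$ has a stable factor in $\Sigma(M)$.

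The points $c$ obtained in this way, as $M$ runs over $O$, form a constructible set. By Lemma~\ref{LEMmove} it is infinite, so its complement is finite.
\end{proof}

\section{Products of dual canonical vectors}\label{SECT5}

\subsection{}\label{SS5.1}
We use graded modules over the symmetric quiver Hecke algebra of $\g$ over $\C$ \cite{KL}. By \cite{VV}, its self-dual simple modules $V(x)$ correspond to the vectors $b(x)$. Moreover it is Morita equivalent to a nonnegatively graded algebra, semisimple in degree $0$, over which the $V(x)$ lie in degree $0$. We call the grading shift of a composition factor its {\em level}. In any finite-dimensional module, the factors of highest level form a semisimple submodule.

We shift the induction product of modules of weights $\beta,\beta'$ by $(\beta,\beta')/2$, and denote it by $\circ$. The dual of $V(x)\circ V(y)$ is then $V(y)\circ V(x)$.

For a module $X$ put $X_a=e_{i_r}^{(a_r)}\cdots e_{i_1}^{(a_1)}X$, where $e_i$ removes an initial letter $i$. This is an exact functor, and $\dim V(x)_a$ is the coefficient of $t^a$ in $b(x)$. By Mackey's theorem, $(X\circ X')_c$ has a natural filtration whose factors are the $X_a\otimes X'_b$ with $a+b=c$, shifted by $\<a,b\>$. The lexicographically larger $a$ lie lower in the filtration. In particular $V(x+y)$ occurs once in $V(x)\circ V(y)$, at level $\<x,y\>$. For $V=V(x)$, the extreme terms of the filtration give natural maps
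\[
\iota_V:X_b\hookrightarrow(V\circ X)_{x+b},\qquad
\pi_V:(X\circ V)_{b+x}\twoheadrightarrow X_b .
\]

Let $V_\zeta=\C[\zeta]\otimes V$ be obtained by adding $\zeta$ to the polynomial generators. The maps $\iota_V,\pi_V$ have analogues for $V_\zeta$. Consider the sum of the polynomial generators belonging to the $k$th divided power. On the factor $(V_\zeta)_a\otimes X_b$ its only eigenvalue is $a_k\zeta$. So the image of $\iota_V$ is the joint generalized eigenspace for the eigenvalues $x_k\zeta$. After $\zeta$ is inverted, $\pi_V$ is the projection onto the corresponding eigenspace.

We recall from \cite[\S\S2.2, 3.2]{KKKO} the $R$-matrix $V_\zeta\circ X\to X\circ V_\zeta$. It is natural in $X$, compatible with products, and invertible over $\C[\zeta^{\pm1}]$. For $W$ simple, we divide it by the largest possible power of $\zeta$. This gives a map $r_{V,W}$ which is nonzero at $\zeta=0$; let $\Lambda(V,W)$ be its degree. If $\Lambda(V,W)+\Lambda(W,V)=0$, then $r_{V,W}$ is an isomorphism. If $S$ is a composition factor of $V\circ V'$, then
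\begin{equation}\label{eqsub}
\Lambda(S,W)\le\Lambda(V,W)+\Lambda(V',W),\qquad
\Lambda(W,S)\le\Lambda(W,V)+\Lambda(W,V').
\end{equation}

\subsection{}
Let $V=V(x)$ and $W=V(y)$. For cluster monomials, the link between $R$-matrices and Newton polytopes in the next lemma goes back to \cite{Ca,CFM}.

\begin{lemma}\label{LEMR}
We have $\Lambda(V,W)\ge2\sigma(y,x)$. The highest level in $W\circ V$ is at least $\Lambda(V,W)/2$.
\end{lemma}

\begin{proof}
Let $W_b\ne0$. By the description through eigenspaces, $\pi_V\,r_{V,W}\,\iota_V$ is an injective endomorphism of $\C[\zeta]\otimes W_b$. Its degree $\Lambda(V,W)-2\<b,x\>$ is therefore $\ge0$. Proposition~\ref{PRONewt}(b) gives the first assertion.

A factor of the image of $r_{V,W}$ at $\zeta=0$ has level $-k$ in $V\circ W$ and level $k'$ in $W\circ V$, with $k+k'=\Lambda(V,W)$. By duality, $k$ is also a level of $W\circ V$.
\end{proof}

\begin{lemma}\label{LEMsoc}
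If $S$ is a simple submodule of $X\circ W$ with label $s$, then $\pi_W$ is injective on $S_s$.
\end{lemma}

\begin{proof}
Let $i=i_1$. The module $S'=e_i^{(s_1)}S$ is simple and $e_iS'=0$. It embeds in a factor $X'\circ W'$ of the Mackey filtration of $e_i^{(s_1)}(X\circ W)$, where $W'=e_i^{(p)}W$. Up to shift, $X'\circ W'$ is coinduced from $W'\boxtimes X'$ \cite[Theorem 2.2]{LV}. By adjunction, $W'$ has a nonzero submodule killed by $e_i$. The socle of $W'$ is a sum of copies of $\widetilde e_i^{\,p}W$ \cite[\S3.2]{KL}. So $p=y_1$, and $X'\circ W'$ is the top factor. We continue in the same way with $i_2,\ldots,i_r$.
\end{proof}

In type $A$ the next statement is essentially due to Droschl, whose method we follow (see \cite{D}).

\begin{proposition}\label{PROpure}
If $Z(x)$ and $Z(y)$ are orthogonal, all the factors of $V\circ W$ have level $\<x,y\>$.
\end{proposition}

\begin{proof}
Orient the Dynkin diagram. Then $Z(x)$ is the closure of the conormal bundle of an orbit ${\cal O}_x$ of quiver representations. Let ${\cal P}_x$ be the intersection complex of this orbit. Take $(M,N)\in Z(x)\times Z(y)$ generic, and write $M\oplus N$ as a covector $(e,\xi)$ on the representation space ${\bf E}$. It is generic in $Z(x+y)$, so it lies on no other component.

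Let $\C^*$ act by scaling $M$. The levels of $V(s)$ in $V\circ W$ are given by the shifts with which ${\cal P}_x\boxtimes{\cal P}_y$ is a summand of the hyperbolic restriction of ${\cal P}_s$, up to a normalization independent of $s$ \cite{L1,L2}.

Choose a $\C^*$-stable normal slice ${\bf S}$ to ${\cal O}_{x+y}$ at $e$. Restriction to ${\bf S}$ commutes with hyperbolic restriction, up to a fixed shift. Near $(e,\xi)$, the singular support of ${\cal P}_s|_{\bf S}$ is contained in $T^*_e{\bf S}$. Take the vanishing cycles for the invariant linear function $\xi$ on ${\bf S}$. Near $e$ they are supported at $e$, so they lie in a single degree, independent of $s$.

Vanishing cycles commute with hyperbolic restriction \cite{R}. The same conclusion therefore holds for the hyperbolic restriction of ${\cal P}_s|_{\bf S}$. The fixed locus in ${\bf S}$ is a normal slice to ${\cal O}_x\times{\cal O}_y$. On it, ${\cal P}_x\boxtimes{\cal P}_y$ is a shifted skyscraper sheaf near $e$, whose vanishing cycles are nonzero. So only one shift is possible, the same for all $s$. We read it off from $s=x+y$.
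\end{proof}

\subsection{}
{\it Proof of Theorem~\ref{TH2}.}
Let $b_1=b(x)$ and $b_2=b(y)$. By \ref{SS4.1} and Theorem~\ref{THsat}, conditions (i) and (ii) are both equivalent to $x\perp y$. By Proposition~\ref{PROpure}, (i) implies (iii). Applying this to $nx$ and $y$ and using duality, we see that (i) implies (iv). If (iii) holds, the only level of $W\circ V$ is $\<y,x\>$ and that of $V\circ W$ is $\<x,y\>$. Then $x\perp y$ by Lemma~\ref{LEMR}.

Assume (iv), and put $V^n=V(nx)$. The modules $V^n\circ W$ and $W\circ V^n$ have the same factors, with levels differing by $2n\<x,y\>$. A factor of highest level, with label $nx+y+\gamma$, is a submodule of both.

Apply Lemma~\ref{LEMsoc} to $W\circ V^n$. It shows that $W_{y+\gamma}\ne0$, so $\gamma$ stays in a finite set as $n$ varies. It also shows that the highest level of $W\circ V^n$ is $n\<y+\gamma,x\>+O(1)$. Applied to $V^n\circ W$, the lemma shows that $nx+\gamma$ is an exponent of $b(nx)$. So for generic $M\in Z(nx)$, the module $M^+$ has a submodule of class $\gamma$. The modules of class $\gamma$ form a bounded family, and by (\ref{eqc}) the numbers $n\<\gamma,x\>$ are bounded above.

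The highest levels of $W\circ V^n$ and $V^n\circ W$ are thus at most $n\<y,x\>+O(1)$ and $n\<x,y\>+O(1)$. By Lemma~\ref{LEMR} they are at least $n\sigma(y,x)$ and $n\sigma(x,y)$. Hence $x\perp y$. \qed

\medskip
If $x\perp y$, then $V\circ W$ is semisimple, $\Lambda(V,W)=2\<y,x\>$, and $r_{V,W}$ is an isomorphism. Together with (\ref{eqsub}) and Lemma~\ref{LEMR}, this gives:

\begin{corollary}\label{CORher}
Let $x\perp y$, and let $V(2x+\gamma)$ be a factor of $V\circ V$. Then $(2x+\gamma)\perp y$ and $\<\gamma,y\>=0$.
\end{corollary}

\subsection{}
For real $V$, Kang, Kashiwara, Kim and Oh study $V\circ W$ by exchanging the two copies of $V$ in $V\circ V\circ W$ (see \cite{KKKO}). The next proposition extends this idea to imaginary $V$.

\begin{proposition}\label{PROswap}
Let $x\perp y$, and let $V(x+y+\gamma)$ be a factor of $V\circ W$ with $\gamma\ne0$. Then $V\circ V$ has a factor $V(2x+\gamma')$, with $\gamma'\ne0$, such that $V(2x+y+\gamma)$ is a factor of $V(2x+\gamma')\circ W$.
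\end{proposition}

\begin{proof}
Put $s=x+y+\gamma$. Let $P$ be the projective cover of $V(x+s)$, and let $\Psi(X)$ be the space of maps of all degrees from $P$ to $X$. Suppose that the conclusion fails. Then the exact functor $\Psi(-\circ W)$ kills every factor of $V\circ V$ other than $V(2x)$.

Put $X_1=V_\zeta\circ V$ and $X_2=V\circ V_\zeta$. Both specialize to $V\circ V$ at $\zeta=0$, and both $(X_i)_{2x}$ are free of rank one over $\C[\zeta]$. Rescale the $R$-matrix to a map $\rho:X_1\to X_2[\zeta^{-1}]$ which identifies these two free modules, and induces the identity on them at $\zeta=0$. Let $X_0=X_1\cap\rho^{-1}(X_2)$. Let $f_1:X_0\to X_1$ be the inclusion and $f_2:X_0\to X_2$ the restriction of $\rho$.

The cokernels of $f_1$ and $f_2$ are finite-dimensional. Their factors occur in $V\circ V$, and they are killed by the functor $(-)_{2x}$. The same is true of the image of the difference of the two induced maps $X_0\to V\circ V$. So $\Psi(-\circ W)$ kills these three modules. It follows that $\rho$ induces an isomorphism $\Psi(X_1\circ W)\to\Psi(X_2\circ W)$ which is the identity at $\zeta=0$.

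Since $V\circ W$ is semisimple, it has a simple submodule $S$ with label $s$. Let $S'\subset W\circ V$ be its image under $r_{V,W}$. The composite $(V\circ r_{V,W})(\rho\circ W)$ is a multiple of the $R$-matrix of $V_\zeta$ and $V\circ W$. By naturality it sends $V_\zeta\circ S$ into $(S\circ V_\zeta)[\zeta^{-1}]$. Applying $\Psi$ and setting $\zeta=0$, we obtain
\[
0\ne\Psi(V\circ S')\subset\Psi(S\circ V)\qquad\mbox{in }\Psi(V\circ W\circ V).
\]
So $V(x+s)$ is a factor of $(V\circ S')\cap(S\circ V)$, and there is a nonzero vector $\xi$ in $(V\circ S')_{x+s}\cap(S\circ V)_{x+s}$.

The vector $\xi$ lies in the image of $\iota_V$, taken for the first factor. Its image under $\pi_V$, taken for the last factor, spans $S_s$. Now $\pi_V$ maps the image of $\iota_V$ in $(V\circ W\circ V)_{x+s}$ into the image of $\iota_V$ in $(V\circ W)_s$. To see this, replace the first factor by $V_\zeta$ and use the eigenspaces of \ref{SS5.1}. Hence $S_s\subset\iota_V(W_{y+\gamma})$. As $\gamma\ne0$, this bottom term of the Mackey filtration is killed by $\pi_W$. This contradicts Lemma~\ref{LEMsoc}.
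\end{proof}

\subsection{}
{\it Proof of Theorem~\ref{TH1}.}
Suppose that $\Ext^1_\Pi$ vanishes on $O_1\times O_2$, where $O_1\subset Z(x)^\circ$ and $O_2\subset Z(y)^\circ$ are dense and open. Then $x\perp y$, and we define $\X,\Y$ as in \ref{SS4.1}. Call $\gamma\in D$ a {\em drop} of $(u,v)\in\X\times\Y$ if $b(u+v+\gamma)$ occurs in $b(u)b(v)$. We assume that $(x,y)$ has a nonzero drop, and derive a contradiction.

Let $\gamma\ne0$ be a drop of $(u,v)$. Proposition~\ref{PROswap}, Corollary~\ref{CORher} and Proposition~\ref{PRONewt}(c) give a label $u'=2u+\gamma'\in\X$ such that
\begin{equation}\label{eqd}
\gamma'\in D\setminus\{0\},\quad \<\gamma',\Y\>=0,\quad \Delta(u')\subset2\Delta(u),\quad
\gamma-\gamma'\mbox{ is a drop of }(u',v).
\end{equation}
We call $u'$ a {\em successor} of $u$. Successors of $v$ are defined symmetrically.

\smallskip
{\it Step 1.} Using successors of $v$ and induction on $\gamma$, we see that every drop $\gamma$ is a difference of two elements of $\Y$, and satisfies $\<\gamma,\X\>=0$. In (\ref{eqd}), $\gamma'$ is a difference of two drops. So $\gamma'=v_2-v_1$ with $v_i\in\Y$, and $\<\gamma',\X\>=0$. From $u'+v_1=2u+v_2$ we get
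\[
\Delta(u')+\Delta(v_1)=2\Delta(u)+\Delta(v_2).
\]
For $z\in\X$ we have $\sigma(v_1,z)=\<v_1,z\>=\<v_2,z\>=\sigma(v_2,z)$. Hence
\begin{equation}\label{eqv}
\sigma(u',z)=2\sigma(u,z)\qquad(z\in\X).
\end{equation}
The symmetric statement holds for successors of $v$.

\smallskip
{\it Step 2.} Consider all the pairs obtained from $(x,y)$ by repeatedly passing to successors. Among them choose $(u,v)$ with a nonzero drop $\gamma$ which is minimal. By (\ref{eqd}) and minimality, $u'=2u+\gamma$ and $v'=2v+\gamma$ are both successors.

Choose $d$ so that $x,y,2u,2v$ are small, and take $\theta=z+w$ as in \ref{SS4.1}. Then $\<\gamma,\theta\>=0$. By (\ref{eqth}), (\ref{eqd}) and (\ref{eqv}), there is $m$ such that
\[
\Delta(2u)\subset m\Delta(x),\qquad \sigma(2u,\theta)=m\,\sigma(x,\theta).
\]
Similar relations hold for $2v$ and $y$.

\smallskip
{\it Step 3.} We have $2u+v'=u'+2v$. By Theorem~\ref{THsat}, a generic module with this label can be written in two ways,
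\[
M'\oplus N''\simeq M''\oplus N',
\]
where $M',M'',N',N''$ are generic in $Z(2u),Z(u'),Z(2v),Z(v')$ respectively. Write $M'=K\oplus K'$ and $M''=K\oplus K''$, where $K'$ and $K''$ have no common summand. By the Krull--Schmidt theorem, $K'$ is also a summand of $N'$.

Cancelling $\Delta(K)$ in $\Delta(M'')\subset\Delta(M')$, we get $\Delta(K'')\subset\Delta(K')$. So $\gamma=x(K'')-x(K')$ is a convex combination of classes of submodules of $(K')^+$. On these submodules $\<-,w\>\le0$, because $K'$ is a summand of $M'$, and $\<-,z\>\le0$, because it is a summand of $N'$. In particular $\tau_\theta(K')^+=0$. Since $\gamma\ne0$ and $\<\gamma,\theta\>=0$, the module $(K')^+$ has a nonzero $\theta$-semistable submodule, hence a stable one $S$. This $S$ embeds in both $(M')^+/\tau_\theta(M')^+$ and $(N')^+/\tau_\theta(N')^+$.

\smallskip
{\it Step 4.} Only finitely many elements of ${\cal S}$ are isolated in their moduli spaces. As $M'$ is generic, Lemma~\ref{LEMmove} shows that $S$ is not one of them. Choose a family $S(c)$ through $S$, and apply Proposition~\ref{PROcurve} on both sides. For almost all $c$ we find $M\in O_1$ and $N\in O_2$ with $S(c)\in\Sigma(M)\cap\Sigma(N)$. By Lemma~\ref{LEMjump}, $\Ext^1_\Pi(M,N)\ne0$. This is the desired contradiction. \qed

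\section{Applications to affine Hecke algebras and quantum affine algebras}\label{SECT6}

\subsection{}
Consider the affine Hecke algebras of type $GL_m$, with a parameter of infinite order. A multisegment ${\bf m}$ labels a simple module $L({\bf m})$, and also a component $Z_{\bf m}$ of type $A$. By the dual form of Ariki's theorem \cite{A,LNT}, the multiplication of $\Bs$ at $q=1$ describes the composition factors of the induction product $\odot$. Theorems~\ref{TH1} and~\ref{TH2} therefore give:

\begin{corollary}\label{CORH}
Let ${\bf m},{\bf n}$ be any two multisegments.

{\rm(a)} If $Z_{\bf m}$ and $Z_{\bf n}$ are strongly orthogonal, then $L({\bf m})\odot L({\bf n})$ is simple.

{\rm(b)} If $L(k{\bf m})\odot L(l{\bf n})$ is simple for some $k,l\ge1$, then $Z_{\bf m}$ and $Z_{\bf n}$ are orthogonal.
\end{corollary}

The same statements hold for parabolic induction for general linear groups over a non-archimedean local field. There (a) is the ``if'' part of \cite[Conjecture 3.4.A]{LM2}. Part (b), with $k=l=1$, is its ``only if'' part with an arbitrary dense open subset of $Z_{\bf m}\times Z_{\bf n}$ in place of a product.

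\subsection{}
Let $Q$ be an orientation of the Dynkin diagram of $\g$. Hernandez and Leclerc \cite{HL} attach to $Q$ a tensor category ${\cal C}_Q$ of finite-dimensional representations of $U_q(\widehat\g)$. They identify its Grothendieck ring with the graded dual of $U(\n)$, in such a way that the simple modules correspond to $\Bs$. A simple module $V$ of ${\cal C}_Q$ thus has a component $Z_V$.

\begin{corollary}
Let $V,W$ be simple modules of ${\cal C}_Q$. If $Z_V$ and $Z_W$ are strongly orthogonal, then $V\otimes W$ is simple. If $V\otimes W$ is simple, then $Z_V$ and $Z_W$ are orthogonal.
\end{corollary}

\end{document}
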